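\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{A Gaussian correlation inequality for the level sets\\ of many plurisubharmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the complements of any finite family of balanced pseudoconvex domains are positively correlated under the complex Gaussian measure. Equivalently, a product inequality holds for arbitrary nonnegative increasing functions of any number of circular-symmetric plurisubharmonic functions. The real analogue fails already for three slabs. One consequence is a sharp plank theorem for homogeneous polynomials. The proof uses a complex Monge--Amp\`ere inequality and Gaussian random matrices to represent each domain by a module of vector-valued polynomials.
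\end{abstract}

\section{Introduction}

Barthe and Cordero-Erausquin \cite{BC} proved that two plurisubharmonic functions of moderate growth, one of which is circular-symmetric, have nonnegative covariance under the complex Gaussian measure. Their theorem is a complex counterpart of Hu's inequality for convex functions \cite{Hu}, and it extends the moment inequality of Arias de Reyna \cite{Arias}. Two deeper results are known in $\R^n$. Royen's theorem \cite{Royen} (see also \cite{Milman,NT}) gives the correlation of two symmetric convex \emph{sets}. The Gaussian product inequality, recently proved by Ouimet and Greaves \cite{OG}, gives $\E\prod_j|X_j|^{p_j}\ge\prod_j\E|X_j|^{p_j}$ for \emph{any number} of factors (see \cite{Wang} for related inequalities). A common extension would be a lower bound for the probability that many norms are large at the same time. This bound is false in $\R^n$. We show that it is true in $\C^n$, for all circular-symmetric plurisubharmonic functions.

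Let $\ell$ be the Lebesgue measure on $\C^n$, and let $d\gamma=\pi^{-n}e^{-|z|^2}d\ell$. We abbreviate plurisubharmonic to psh, and we write $D^2_\C u=(\partial^2_{z_j\overline{z_k}}u)_{j,k}$ and $z\cdot w=\sum z_jw_j$. A function or a set is \emph{circular-symmetric}, or just \emph{circular}, if it is invariant under all the maps $z\mapsto e^{i\theta}z$.

\begin{thm}[Correlation for the level sets of psh functions]\label{thm:main}
Let $u_1,\dots,u_N$ be circular psh functions on $\C^n$, and let $\chi_1,\dots,\chi_N:[-\infty,\infty)\to[0,\infty)$ be nondecreasing. Then
\[
\int\prod_{j=1}^N\chi_j(u_j)\,d\gamma\ \ge\ \prod_{j=1}^N\int\chi_j(u_j)\,d\gamma .
\]
\end{thm}

The nonempty sets of the form $\{u<0\}$, with $u$ circular and psh, are exactly the balanced pseudoconvex domains: given such a domain, take for $u$ the logarithm of its Minkowski functional \cite{JP}. Examples are the unit balls of complex seminorms and the sets $\{|F|<1\}$ with $F$ a homogeneous polynomial of positive degree. Theorem~\ref{thm:main} is equivalent to the statement that any such domains satisfy
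\begin{equation}\label{eq:sets}
\gamma(A_1^c\cap\dots\cap A_N^c)\ \ge\ \gamma(A_1^c)\cdots\gamma(A_N^c).
\end{equation}
Indeed, each set $\{\chi_j(u_j)>s\}$ is empty, or is $\C^n$, or is an increasing union of sets $\{u_j\ge c\}$, and one integrates over the levels. By composing with linear maps, we get in particular that every centered complex Gaussian vector $X$ satisfies
\[
\mathbb P\big(\|X\|_j\ge s_j\text{ for all }j\big)\ \ge\ \prod_j\mathbb P\big(\|X\|_j\ge s_j\big)
\]
for arbitrary complex seminorms $\|\cdot\|_j$ and thresholds $s_j$.

The case $N=2$ already contains the theorem of \cite{BC}: average the non-symmetric function over the circle, and write the covariance as an integral of covariances of level sets. For $N=2$, inequality \eqref{eq:sets} also reads $\gamma(A_1\cap A_2)\ge\gamma(A_1)\gamma(A_2)$, which for convex domains is a case of Royen's theorem. The main content of Theorem~\ref{thm:main} lies in the case $N\ge3$. It does not follow by induction, because a union of pseudoconvex domains need not be pseudoconvex, and the inductive step is in fact false (see the end of Section~\ref{sec:proof}). We have not found \eqref{eq:sets} in the literature, even for three convex domains.

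We prove a stronger statement, which allows translations and describes the number of domains that a Gaussian point avoids.

\begin{thm}\label{thm:count}
Let $A_1,\dots,A_N$ be balanced pseudoconvex domains in $\C^n$, and let $x_1,\dots,x_N\in\C^n$. Set $\nu(z)=\#\{j:\ z\notin x_j+A_j\}$, and let $\nu'$ be a sum of independent Bernoulli variables with means $\gamma(A_j^c)$. Then, for every nondecreasing convex function $\Phi$,
\[
\int\Phi(\nu)\,d\gamma\ \ge\ \E\,\Phi(\nu').
\]
If all the $x_j$ are zero, this holds for every convex function $\Phi$.
\end{thm}

The choice $\Phi(y)=(y-N+1)_+$ gives
\begin{equation}\label{eq:shift}
\gamma\Big(\bigcap_j(x_j+A_j)^c\Big)\ \ge\ \prod_j\gamma(A_j^c),
\end{equation}
hence \eqref{eq:sets} and Theorem~\ref{thm:main}. Dilating the sets in \eqref{eq:shift} leads to a covering theorem.

\begin{thm}\label{thm:plank}
Let $A_1,\dots,A_N$ be balanced pseudoconvex domains, and let $r_j=\operatorname{dist}(0,A_j^c)$. If translates of $A_1,\dots,A_N$ cover a Euclidean ball of radius $r$, then $\sum_jr_j^2\ge r^2$.

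In particular, let $F_1,\dots,F_N$ be homogeneous polynomials of degrees $d_j\ge1$ with $\max_{|z|=1}|F_j|=1$, and let $r_j>0$ satisfy $\sum_jr_j^2\le1$. Then there is a unit vector $z$ such that
\[
|F_j(z)|\ge r_j^{d_j}\qquad\text{for every }j.
\]
\end{thm}

To see this, center the ball at $0$, assume that all $r_j$ are finite, and write $A_j=\{u_j<0\}$. For $\rho>r_j$, the set $A_j^c\cap\{|z|<\rho\}$ has positive volume, since otherwise the sub-mean value inequality would make $u_j$ negative on $\{|z|<\rho\}$. Hence $\gamma(sA_j^c)\ge e^{-(r_j^2+o(1))s^2}$ as $s\to\infty$. For the dilated sets, the left side of \eqref{eq:shift} is at most $\gamma(|z|\ge sr)=e^{-(r^2+o(1))s^2}$. This proves the first assertion. For the second, take $A_j=\{|F_j|<r_j^{d_j}\}$. If these open sets covered the unit sphere, they would cover a ball of radius greater than $1$.

The functions $F_j=z_j^{d_j}$ show that Theorem~\ref{thm:plank} is sharp. For linear forms it is Ball's complex plank theorem \cite{Ball} (see also \cite{OM}). Glazyrin, Karasev and Polyanskii \cite{GKP1,GKP2} extended that theorem to noncentral planks and to the distance from the zero sets of polynomials. Simultaneous lower bounds for the values of polynomials were studied in \cite{CPR}. Taking $r_j^2=d_j/\sum_id_i$ and multiplying the $N$ inequalities recovers Pinasco's bound for the norm of a product \cite{Pinasco}. The first assertion is a complex analogue of Kadets' theorem on inradii \cite{Kadets}.

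Our proof is a dimension count. To a domain $A$ we attach a free module of vector-valued polynomials whose Bergman density almost vanishes on $A$, and whose weighted rank is almost $\gamma(A^c)$. Under tensor products the ranks multiply and the vanishing persists, which gives \eqref{eq:sets}. The module is the kernel of a random matrix of polynomials, whose covariance satisfies a Monge--Amp\`ere inequality on $A$. Section~\ref{sec:tools} prepares these tools, and Section~\ref{sec:proof} constructs the module and completes the proof.

\section{Bergman kernels}\label{sec:tools}

Let $R=\C[z_1,\dots,z_n]$, and let $R_k$ be the space of homogeneous polynomials of degree $k$. For a parameter $t\ge1$, set
\[
q=\frac{t}{t+1},\qquad d\gamma_t=\Big(\frac t\pi\Big)^ne^{-t|z|^2}d\ell .
\]
We will use that $t(1-q)=q$ and $\sum_kq^k\dim R_k=(1-q)^{-n}=(t+1)^n$. Let $H$ be the closure of $R$ in $L^2(\gamma_t)$. Its reproducing kernel is $e^{tz\cdot\overline w}$. For a Borel set $K$, the Toeplitz operator $T_K$ on $H$ is defined by $\langle T_KF,F\rangle=\int_K|F|^2d\gamma_t$. It satisfies $0\le T_K\le\Id$, and it preserves each $R_k$ when $K$ is circular.

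A \emph{graded space} is a finite-dimensional Hermitian space with an orthogonal decomposition $W=\bigoplus_{e\ge0}W_e$. The elements of $R_k\otimes W_e$ have \emph{degree} $k+e$, and $\mathcal D$ denotes the operator on $H\otimes W$ that multiplies them by $k+e$. For a graded subspace $X=\bigoplus X_e$, and for an operator $Y$ on $W$ with diagonal blocks $Y_{ee}$, put
\[
|X|_q=\sum_eq^e\dim X_e,\qquad
\omega_W(Y)=\frac1{|W|_q}\sum_eq^e\Tr Y_{ee},\qquad
\varrho=\frac{(1-q)^n}{|W|_q}\,q^{\mathcal D}.
\]
Then $\omega_W$ is a positive functional with $\omega_W(\Id)=1$, and $\Tr\varrho=1$. The quantities $|W|_q$ and $\omega_W$ are multiplicative under tensor products of graded spaces.

Let $V$ be a linear subspace of $R\otimes W$, with orthonormal basis $(f_i)$. Its \emph{Bergman density} is the operator $B_V(z)=e^{-t|z|^2}\sum_if_i(z)f_i(z)^*$ on $W$. Equivalently,
\begin{equation}\label{eq:extremal}
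\langle B_V(z)v,v\rangle=e^{-t|z|^2}\sup\big\{|\langle F(z),v\rangle|^2:\ F\in V,\ \|F\|\le1\big\}.
\end{equation}
Thus $B_V$ increases with $V$, and $0\le B_V\le\Id$. We also have $B_{V\otimes W'}=B_V\otimes\Id$ for any other graded space $W'$. We set $\beta_V=\omega_W(B_V)$, a function with values in $[0,1]$.

\begin{lem}[Dimension count]\label{lem:count}
\leavevmode
\begin{enumerate}
\item[(a)] If $K$ is a circular Borel set, then $\int_{\sqrt qK}\beta_V\,d\gamma=\sum_i\langle\varrho\,(T_K\otimes\Id)f_i,f_i\rangle$.
\item[(b)] Let $U$ be an injective linear map of $R\otimes W$ into itself that does not raise the degree. If $X\subset W$ is graded and $V=U(R\otimes X)$, then $\int\beta_V\,d\gamma\ge|X|_q/|W|_q$.
\item[(c)] If $I\subset R\otimes W$ is an $R$-submodule and $I^x=\{F(\cdot-x):F\in I\}$, then $B_{I^x}(z)\le B_I(z-x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F=\sum_eF_e\in R\otimes W$, with $F_e$ taking values in $W_e$. The change of variables $z=\sqrt q\,w$ gives
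\[
\int_{\sqrt qK}\omega_W(FF^*)\,e^{-t|z|^2}d\gamma=\frac{(1-q)^n}{|W|_q}\sum_eq^e\int_K|F_e(\sqrt q\,w)|^2d\gamma_t=\langle\varrho\,(T_K\otimes\Id)F,F\rangle .
\]
Summing over the basis proves (a).

For (b), list a homogeneous basis of $R\otimes X$ by nondecreasing degrees $k_i$, apply $U$, and orthonormalize. We obtain a basis $(f_i)$ of $V$ in which $f_i$ has degree at most $k_i$, so that $\langle q^{\mathcal D}f_i,f_i\rangle\ge q^{k_i}$. Since $\sum_iq^{k_i}=(1-q)^{-n}|X|_q$, the claim follows from (a) with $K=\C^n$.

For (c), let $G=F(\cdot-x)$ with $F\in I$, and put $\widetilde F(z)=e^{-tz\cdot\overline x-t|x|^2/2}F(z)$. Expanding the exponential shows that $\widetilde F$ lies in the closure of $I$. Moreover $\|\widetilde F\|=\|G\|$, and the vectors $e^{-t|z|^2/2}G(z)$ and $e^{-t|z-x|^2/2}\widetilde F(z-x)$ differ by a scalar of modulus one. Now use \eqref{eq:extremal}.
\end{proof}

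The next lemma is the only place where plurisubharmonicity is used. We write $\mathcal E\psi(z)=\frac12\frac d{ds}\psi(sz)\big|_{s=1}$ and $J_\psi=\det(\Id+D^2_\C\psi)$.

\begin{lem}[A Monge--Amp\`ere inequality]\label{lem:MA}
Let $A=\{u<0\}$, where $u\not\equiv-\infty$ is circular and psh. Let $K\subset A\setminus\{0\}$ be compact, and let $\alpha>\gamma(A)$. There are an integer $m_0\ge1$ and homogeneous polynomials $g_1,\dots,g_r$, with $g_1$ a nonzero constant, such that $\psi=\frac1{m_0}\log\sum_i|g_i|^2$ satisfies
\begin{equation}\label{eq:MA}
\alpha\,J_\psi>e^{\mathcal E\psi}\qquad\text{on }K.
\end{equation}
\end{lem}

The corresponding equation is of K\"ahler--Ricci soliton type. We approach it through a weighted form of Donaldson's balanced metrics \cite{Donaldson}, as Berman and Witt Nystr\"om \cite{BWN} do on compact manifolds. We need $\psi$ itself to be psh, and not only $|z|^2+\psi$, a property reminiscent of Caffarelli's contraction theorem \cite{Caffarelli}. It will come from Berndtsson's theorem \cite[Theorem 1.1]{Berndtsson}: \emph{if $\varphi$ is psh on $\C^n\times\C^n$ and $\mathcal K_z$ is the Bergman kernel of the weight $e^{-\varphi(z,\cdot)}$, then $\log\mathcal K_z(0,0)$ is a psh function of $z$, or is identically $-\infty$.}

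\begin{proof}
\emph{Step 1: a Lipschitz weight.} A radial mollification $\widetilde u\ge u$ with small enough radius satisfies $\widetilde u\le-\eta$ on $K$ for some $\eta>0$. Let $v=(\widetilde u+\eta)_+$. Choose $\rho$ with $K\subset\{|z|\le\rho\}$, and $C>\max_{|z|\le\rho+1}v$. Define $\widetilde v=\max(v,C(|z|-\rho))$ for $|z|\le\rho+1$, and $\widetilde v=C(|z|-\rho)$ elsewhere. This function is nonnegative, circular, psh and Lipschitz, and $K\subset\{\widetilde v=0\}\subset A$. So a large multiple $\phi$ of $\widetilde v$ vanishes on $K$ and satisfies
\[
\alpha_0:=\int e^{-\phi}d\gamma<\alpha .
\]
Let $L$ be a Lipschitz constant for $\phi$.

\emph{Step 2: a fixed point.} For a circular Lipschitz psh function $h$, let
\[
\mathcal K_h(z)=\sup\Big\{|G(z)|^2:\ G\text{ entire},\ \int|G|^2e^{-h}d\gamma_t\le1\Big\},\qquad \Lambda h(z)=\log\mathcal K_h(z)-t|z|^2 .
\]
By circular symmetry, the weighted Bergman space is the orthogonal sum of the $R_k$. Hence $\mathcal K_h=\sum_k\mathcal K_{h,k}$, where $\mathcal K_{h,k}$ is homogeneous of degree $2k$ and $\int\mathcal K_{h,k}\,e^{-h}d\gamma_t=\dim R_k$. In particular,
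\begin{equation}\label{eq:mass}
\Lambda h(0)=-\log\int e^{-h}d\gamma_t,\qquad \int\mathcal K_h(\sqrt q\,w)\,e^{-h(w)}d\gamma_t(w)=(t+1)^n .
\end{equation}
The substitution $F(w)=G(z+w)e^{-tw\cdot\overline z-t|z|^2/2}$ gives
\begin{equation}\label{eq:translate}
\Lambda h(z)=\log\sup\Big\{|F(0)|^2:\ F\text{ entire},\ \int|F(w)|^2e^{-h(z+w)}d\gamma_t(w)\le1\Big\}.
\end{equation}
It follows that $\Lambda h$ has the same Lipschitz bound as $h$. By Berndtsson's theorem, applied to $t|w|^2+h(z+w)$, the function $\Lambda h$ is psh. It is clearly circular.

Let $\mathcal C$ be the set of circular psh functions that are $3L$-Lipschitz and vanish at $0$. It is convex, and compact for locally uniform convergence. For $\psi\in\mathcal C$, put
\[
h_\psi(w)=t\psi(\sqrt q\,w)+\phi(\sqrt q\,w),\qquad \mathcal T\psi=\frac1t\big(\Lambda h_\psi-\Lambda h_\psi(0)\big).
\]
Since $\sqrt q\,(3t+1)\le3t$, the map $\mathcal T$ sends $\mathcal C$ into itself. It is also continuous. Indeed, each $\mathcal K_{h_\psi,k}(z)$ depends continuously on $\psi$, because Gram matrices converge by dominated convergence. Moreover $\mathcal K_{h_\psi,k}(z)\le4^{-k}\mathcal K_{h_\psi}(2z)$, and $\mathcal K_{h_\psi}(2z)$ is bounded uniformly in $\psi\in\mathcal C$ by \eqref{eq:mass} and the Lipschitz bound. This gives pointwise continuity, which suffices on $\mathcal C$.

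The Schauder--Tychonoff theorem provides $\psi_t\in\mathcal C$ and a constant $\mu$ such that $\Lambda h=t\psi_t+\mu$, where $h=h_{\psi_t}$. The second identity in \eqref{eq:mass} becomes
\[
(t+1)^n=e^\mu\int e^{tq|w|^2-\phi(\sqrt q\,w)}d\gamma_t(w)=e^\mu(t+1)^n\alpha_0 .
\]
Thus $\mu=\log(1/\alpha_0)$, for every $t$.

\emph{Step 3: a smooth solution of \eqref{eq:MA}.} Let $\tau$ be a positive definite Hermitian matrix, and let $\xi$ be a centered complex Gaussian vector with $\E\,\xi_j\overline{\xi_k}=\tau_{jk}/t$. In \eqref{eq:translate} it is enough to use functions $F$ that come from polynomials $G$, and these satisfy $\E\log|F(\xi)|\ge\log|F(0)|$. Writing the integral as an expectation with respect to $\xi$, Jensen's inequality gives
\[
\int|F(w)|^2e^{-h(z+w)}d\gamma_t(w)\ \ge\ |F(0)|^2\exp\big(-\E\,h(z+\xi)-c(\tau)\big),
\]
where $c(\tau)=\Tr\tau-\log\det\tau-n$. Therefore
\[
t\psi_t(z)+\log\frac1{\alpha_0}\le t\,\E\,\psi_t\big(\sqrt q(z+\xi)\big)+\E\,\phi\big(\sqrt q(z+\xi)\big)+c(\tau).
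\]
Convolve this inequality in $z$ with a smooth radial probability density supported in $\{|y|\le\delta\}$, and let $g$ be the convolution of $\psi_t$ with this density. By the Lipschitz bounds and $t(1-\sqrt q)\le1$,
\[
\log\frac1{\alpha_0}\le t\Big(\E\,g\big(\sqrt q(z+\xi)\big)-g(z)\Big)+\E\,\phi\big(\sqrt q(z+\xi)\big)+c(\tau)+4L\delta .
\]
The function $g$ is smooth, circular and psh. Its derivatives of orders one to three are bounded on $\C^n$, independently of $t$. For $z\in K$, take for $\tau$ the transpose of $(\Id+D^2_\C g(z))^{-1}$, which stays in a compact set of positive definite matrices. Taylor's formula and $\phi(z)=0$ give, uniformly on $K$ as $t\to\infty$,
\[
\log\frac1{\alpha_0}\le\sum_{j,k}\tau_{jk}\,\partial^2_{z_j\overline{z_k}}g-\mathcal Eg+c(\tau)+4L\delta+o(1)=\log J_g-\mathcal Eg+4L\delta+o(1).
\]
Choose $\delta$ small and then $t$ large. Since $\alpha_0<\alpha$, the function $g$ satisfies \eqref{eq:MA}.

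\emph{Step 4: approximation.} Condition \eqref{eq:MA} is open in $C^2(K)$. So it suffices to approximate $g$ in $C^2(K)$ by functions of the required form, which we call algebraic. We use Demailly's theorem \cite[Proposition 3.1]{Demailly}: if $g$ is continuous and psh on a ball, and $(\sigma_i)$ is an orthonormal basis of the Bergman space of that ball with weight $e^{-2mg}$, then $\frac1{2m}\log\sum|\sigma_i|^2\to g$ locally uniformly as $m\to\infty$. On a large centered ball the $\sigma_i$ can be taken homogeneous, with $\sigma_1$ constant. Truncating the sums, we get algebraic functions $p_m$ that converge to $g$ uniformly on a neighborhood of $K$.

For a smooth probability density $\sigma$ on the $n\times n$ matrices, supported near $\Id$, set $f^\sigma(z)=\int f(az)\sigma(a)\,da$. On $\C^n\setminus\{0\}$, the map $f\mapsto f^\sigma$ is an integral operator with a smooth kernel. Hence $p_m^\sigma\to g^\sigma$ in $C^2(K)$. Also $g^\sigma\to g$ in $C^2(K)$ as $\sigma$ concentrates at $\Id$. Finally, $p_m^\sigma$ is a $C^2(K)$ limit of finite averages $\frac1l\sum_{i\le l}p_m(a_iz)$. These averages are algebraic, because a product of sums of squared moduli of homogeneous polynomials is again such a sum.
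\end{proof}

Let $\psi=\frac1{m_0}\log\sum|g_i|^2$ be as in Lemma~\ref{lem:MA}, and let $t=mm_0$ with $m$ an integer. Denote by $(G_i)$ the list of all ordered products of $m$ of the polynomials $g_1,\dots,g_r$, and put $d_i=\deg G_i$. Then
\begin{equation}\label{eq:G}
\sum_i|G_i(z)|^2=e^{t\psi(z)},\qquad \sum_iq^{d_i}|G_i(z)|^2=e^{t\psi(\sqrt q\,z)} .
\end{equation}
The Cauchy--Schwarz inequality gives the next lemma without the factor $J_\psi$. Gaining this factor is essential.

\begin{lem}[Multipliers]\label{lem:mult}
Let $K$ be compact, and let $\lambda$ be a measure with $0\le\lambda\le\one_KJ_\psi e^{-t\psi}\gamma_t$. Let $M_i:H\to L^2(\lambda)$ be the multiplication by $G_i$. Then $\|\sum_iM_iM_i^*\|\le1+o(1)$ as $m\to\infty$, uniformly in $\lambda$.
\end{lem}

\begin{proof}
The quantity to be bounded is the squared norm of the map $(F_i)\mapsto\sum G_iF_i$. It increases with $\lambda$, so we take $\lambda=\one_KJ_\psi e^{-t\psi}\gamma_t$. Put $\kappa(z,w)=\sum g_i(z)\overline{g_i(w)}$ and $\varphi=|z|^2+\psi$. The operator $\sum M_iM_i^*$ has kernel $e^{tz\cdot\overline w}\kappa(z,w)^m$ with respect to $\lambda$. It is therefore unitarily equivalent to the operator $Q$ on $L^2(K,\ell)$ with kernel
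\[
Q(z,w)=\Big(\frac t\pi\Big)^n\sqrt{J_\psi(z)J_\psi(w)}\;e^{tz\cdot\overline w}\kappa(z,w)^m\,e^{-t\varphi(z)/2-t\varphi(w)/2}.
\]
By the Cauchy--Schwarz inequality, $|Q(z,w)|\le Ct^ne^{-t|z-w|^2/2}$.

Fix $\rho>0$, and cut $\R^{2n}$ along a grid of cubes of side $\rho/\sqrt t$. Let $Q'$ be the average, over all translates of the grid, of the block diagonal part of $Q$. Two points $z,w$ are separated by the grid with probability at most $2n\sqrt t\,|z-w|/\rho$. Schur's test then gives $\|Q-Q'\|\le C'/\rho$, with $C'$ independent of $t$ and $\rho$. It remains to show that, for fixed $\rho$, every diagonal block has norm at most $1+o(1)$.

Let $z_0\in K$ belong to the cube. Near the diagonal, the function $\Psi(z,w)=z\cdot\overline w+\frac1{m_0}\log\kappa(z,w)$ is holomorphic in $z$ and antiholomorphic in $w$. It satisfies $\Psi(w,z)=\overline{\Psi(z,w)}$ and $\Psi(z,z)=\varphi(z)$. Write $z=z_0+x/\sqrt t$ and $w=z_0+y/\sqrt t$, and let $b(x,y)=\sum\partial^2_{z_j\overline{z_k}}\varphi(z_0)\,x_j\overline{y_k}$. Uniformly in $z_0\in K$ and in bounded $x,y$,
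\[
t\Psi(z,w)=t\Psi(z,z_0)+t\Psi(z_0,w)-t\Psi(z_0,z_0)+b(x,y)+O(t^{-1/2}).
\]
Rescale, and conjugate by the unimodular function $e^{it\operatorname{Im}\Psi(z,z_0)}$. The kernel of the block then differs by a uniform $o(1)$ from
\[
\pi^{-n}J_\psi(z_0)\,e^{b(x,y)-b(x,x)/2-b(y,y)/2}.
\]
As $J_\psi(z_0)=\det b$, this is the kernel of an orthogonal projection of $L^2(\C^n,\ell)$, namely the Bergman projection of the weight $e^{-b(x,x)}$. The rescaled cube has fixed volume, so the block has norm at most $1+o(1)$.
\end{proof}

Our last tool is a theorem of Haagerup and Thorbj\o rnsen \cite[Theorem 8.7]{HT}.

\begin{fact}[Least singular value]\label{fact:HT}
Let $(b_\nu)$ be a finite family of linear maps between two finite-dimensional Hilbert spaces, such that $\sum b_\nu^*b_\nu\ge c_1\Id$ and $\|\sum b_\nu b_\nu^*\|\le c_2$, with $0<c_2<c_1$. Let $Y_\nu$ be independent $s\times s$ matrices with independent centered complex Gaussian entries of variance $1/s$. If $\delta<\sqrt{c_1}-\sqrt{c_2}$, then with probability tending to $1$ as $s\to\infty$,
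\[
\Big\|\Big(\sum b_\nu\otimes Y_\nu\Big)v\Big\|\ge\delta\|v\|\qquad\text{for all }v.
\]
\end{fact}

The theorem is stated in \cite{HT} for $c_2=1$ and $\sum b_\nu^*b_\nu=c_1\Id$. The version above follows by applying it to the maps $\sqrt{c_1/c_2}\;b_\nu(\sum b_\mu^*b_\mu)^{-1/2}$.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:count}}\label{sec:proof}

We first represent a single domain by a module.

\begin{prop}\label{prop:module}
Let $A$ be a balanced pseudoconvex domain, and let $\varepsilon>0$. There is an integer $m_0$ such that, for every sufficiently large multiple $t$ of $m_0$, one can find a graded space $W$, a graded subspace $W^0\subset W$ and a degree-preserving automorphism $U$ of the $R$-module $R\otimes W$, for which $I=U(R\otimes W^0)$ satisfies
\[
\Big|\frac{|W^0|_q}{|W|_q}-\gamma(A^c)\Big|\le\varepsilon,\qquad \int_A\beta_I\,d\gamma\le\varepsilon .
\]
\end{prop}

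The module $I$ will be the set of solutions of a random linear system $\Theta(z)F(z)=0$. Globally, the system has $\alpha\approx\gamma(A)$ equations per unknown. Informally, near a point of $A$ it imposes $\alpha J_\psi e^{-\mathcal E\psi}$ conditions per degree of freedom, and this number exceeds $1$ by \eqref{eq:MA}. The solutions are thus pushed out of $A$.

\begin{proof}
If $\gamma(A)=1$, take $W=\C$ and $W^0=0$. Otherwise choose a rational number $\alpha<1$ with $\gamma(A)<\alpha<\gamma(A)+\varepsilon$, and a compact circular set $K\subset A\setminus\{0\}$ with $\gamma(A\setminus K)\le\varepsilon/2$. Let $\psi$ and $m_0$ be given by Lemma~\ref{lem:MA}. Fix $c>1$ such that $\alpha J_\psi>c\,e^{\mathcal E\psi}$ on $K$. Then fix $\eta,\delta>0$ such that
\[
\delta<\sqrt{c(1-\eta)}-\sqrt{1+\eta}.
\]
Three further parameters $t$, $D$ and $s$ will be chosen large, in this order.

Let $t$ be a multiple of $m_0$, and put $\lambda=\frac c\alpha\one_Ke^{-t\psi(\sqrt q\,z)}\gamma_t$. Since $t\psi(z)-t\psi(\sqrt q\,z)\to\mathcal E\psi(z)$ uniformly on $K$, Lemma~\ref{lem:mult} applies to $\lambda$ when $t$ is large. Together with \eqref{eq:G}, it gives
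\begin{equation}\label{eq:margins}
\alpha\sum_iq^{d_i}M_i^*M_i=c\,T_K,\qquad \Big\|\sum_iM_iM_i^*\Big\|\le1+\eta .
\end{equation}
Let $d=\max_id_i$.

\emph{Step 1: the random system.} Fix an integer $D\ge d$. Choose $w_0\ge1$ such that $w_e=w_0q^{-e}$ and $\alpha w_e$ are integers for $0\le e\le D$. Define graded spaces $W$ and $W'$ by
\[
W_e=\C^{w_e}\otimes\C^s,\qquad W'_e=\C^{\alpha w_e}\otimes\C^s\qquad(0\le e\le D).
\]
All degrees then contribute equally to $|W|_q$. For $d_i\le e\le D$, let $Y_{i,e}:W_e\to W'_{e-d_i}$ be independent matrices with independent centered complex Gaussian entries of variance $1/\dim W_e$. Extend them by zero on the other summands of $W$, and set
\[
\Theta(z)=\sum_{i,e}G_i(z)\,Y_{i,e}.
\]
This is an $R$-linear, degree-preserving map from $R\otimes W$ to $R\otimes W'$. Let $I$ be its kernel.

Since one of the $G_i$ is a nonzero constant, $\Theta(0)$ maps each $W_e$ onto $W'_e$ almost surely. Let $W^0=\ker\Theta(0)$, so that $|W^0|_q/|W|_q=1-\alpha$. Let $\sigma$ be a degree-preserving right inverse of $\Theta(0)$, and put $\mathcal N=\sigma(\Theta-\Theta(0))$. This endomorphism of $R\otimes W$ preserves the degree and strictly lowers the index $e$, so it is nilpotent. As $\Theta=\Theta(0)(\Id+\mathcal N)$, we obtain
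\[
I=U(R\otimes W^0)\qquad\text{with }U=(\Id+\mathcal N)^{-1}.
\]
It remains to estimate $\beta_I$ on $A$.

\emph{Step 2: invertibility over $K$.} View $\Theta$ as the operator
\[
S=\sum_{i,e}M_i\otimes Y_{i,e}:\ H\otimes W\longrightarrow L^2(\lambda)\otimes W',
\]
which vanishes on $I$. Cutting each $Y_{i,e}$ into $s\times s$ blocks, we write $S=\sum_\nu b_\nu\otimes Y_\nu$, with $Y_\nu$ as in Fact~\ref{fact:HT}. Here $b_\nu=w_e^{-1/2}M_i\otimes E$, where $E$ runs over the matrix units from $\C^{w_e}$ to $\C^{\alpha w_{e-d_i}}$. These satisfy $\sum E^*E=\alpha q^{d_i}w_e\,\Id$ and $\sum EE^*=w_e\,\Id$. By \eqref{eq:margins}, we therefore have $\|\sum b_\nu b_\nu^*\|\le1+\eta$. The operator $\sum b_\nu^*b_\nu$ acts on $H\otimes\C^{w_e}$ as
\[
\alpha\sum_{i:\,d_i\le e}q^{d_i}M_i^*M_i\otimes\Id\ \le\ c\,T_K\otimes\Id ,
\]
with equality when $e\ge d$. In particular $\E\,S^*S\le c\,T$, where $T=T_K\otimes\Id$ acts on $H\otimes W$.

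Let $H_K\subset H$ be the spectral subspace of $T_K$ for the interval $[1-\eta,1]$. It is finite-dimensional because $T_K$ is compact, and graded because $K$ is circular. Let $P$ be the orthogonal projection of $H\otimes W$ onto $H_K\otimes\bigoplus_{e\ge d}W_e$. It commutes with $T$ and $\mathcal D$. Restrict the $b_\nu$ to $H_K\otimes\bigoplus_{e\ge d}\C^{w_e}$, and apply Fact~\ref{fact:HT} with $c_1=c(1-\eta)$ and $c_2=1+\eta$. For large $s$, with probability greater than $1/2$,
\begin{equation}\label{eq:lower}
\|SPF\|\ge\delta\,\|PF\|\qquad\text{for all }F\in H\otimes W .
\end{equation}
Put $P'=\Id-P$ and $\theta=\Tr(\varrho\,TP')$. By Markov's inequality, with probability at least $1/2$,
\begin{equation}\label{eq:upper}
\Tr\big(\varrho\,P'S^*SP'\big)\le2c\,\theta .
\end{equation}
We fix a realization for which \eqref{eq:lower}, \eqref{eq:upper} and the conclusion of Step~1 all hold.

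\emph{Step 3: the density of $I$.} Let $(f_i)$ be an orthonormal basis of $I$ made of homogeneous elements, so that $\varrho f_i=\varrho_if_i$ with $\varrho_i>0$. Since $SPf_i=-SP'f_i$, inequality \eqref{eq:lower} gives
\[
\langle Tf_i,f_i\rangle\le\|Pf_i\|^2+\langle TP'f_i,f_i\rangle\le\delta^{-2}\|SP'f_i\|^2+\langle TP'f_i,f_i\rangle .
\]
Multiply by $\varrho_i$ and sum. On the right side, complete $(f_i)$ to a homogeneous orthonormal basis of $H\otimes W$. Lemma~\ref{lem:count}(a) and \eqref{eq:upper} yield
\begin{equation}\label{eq:small}
\int_{\sqrt qK}\beta_I\,d\gamma\le(1+2c\,\delta^{-2})\,\theta .
\end{equation}

To bound $\theta$, note that the summands $W_e$ with $e<d$ contribute at most $d/(D+1)$. For the others, use $y\le\eta^{-1}y(1-y)$ on $[0,1-\eta]$. This gives
\[
\theta\le\frac d{D+1}+\frac{\Tr(T_K-T_K^2)}{\eta\,(t+1)^n}.
\]
The last trace is estimated as in Landau's density argument \cite{Landau}. From the reproducing kernel of $H$ and the continuity of translations in $L^1$,
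\[
\Tr(T_K-T_K^2)=\Big(\frac t\pi\Big)^{2n}\int_K\int_{K^c}e^{-t|z-w|^2}d\ell(w)\,d\ell(z)=o(t^n).
\]
Also $\gamma(K\setminus\sqrt qK)\to0$ as $t\to\infty$. For every large $t$ we can therefore choose $D$ so that the right side of \eqref{eq:small} and $\gamma(K\setminus\sqrt qK)$ are both at most $\varepsilon/4$. As $\beta_I\le1$ and $\gamma(A\setminus K)\le\varepsilon/2$, we conclude that $\int_A\beta_I\,d\gamma\le\varepsilon$.
\end{proof}

We can now prove Theorem~\ref{thm:count}. On $\{0,\dots,N\}$, a nondecreasing convex function is a constant plus a nonnegative combination of the functions $(y-k)_+$ with $0\le k<N$. A general convex function differs from a nondecreasing one by a linear term, and $\nu$ and $\nu'$ have the same mean when all $x_j$ vanish. So it suffices to show that
\begin{equation}\label{eq:goal}
\int(\nu-k)_+\,d\gamma\ \ge\ \E\,(\nu'-k)_+\qquad(0\le k<N).
\end{equation}

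Fix $k$ and $\varepsilon>0$. Apply Proposition~\ref{prop:module} to each $A_j$, with a common value of $t$. We obtain graded spaces $W^{(j)}$, subspaces $W^{(j),0}$, automorphisms $U_j$ and modules $I_j$. Let $p_j=|W^{(j),0}|_q/|W^{(j)}|_q$. Regarding $U_j$ as a matrix of polynomials, set
\[
W=W^{(1)}\otimes\dots\otimes W^{(N)},\qquad U(z)=U_1(z-x_1)\otimes\dots\otimes U_N(z-x_N).
\]
Then $U$ is an automorphism of $R\otimes W$ that does not raise the degree. For $\Sigma\subset\{1,\dots,N\}$, let $W_\Sigma\subset W$ be the tensor product of the spaces $W^{(j),0}$ for $j\in\Sigma$ and of their orthogonal complements for $j\notin\Sigma$. Thus $W=\bigoplus_\Sigma W_\Sigma$.

Let $C\subset\C^N$ be a generic subspace of codimension $k$. The subspace $C_\Sigma$ of vectors of $C$ supported in $\Sigma$ then has dimension $(|\Sigma|-k)_+$, for every $\Sigma$. We place $\C^N$ in degree $0$, and define
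\[
X=\bigoplus_\Sigma W_\Sigma\otimes C_\Sigma\subset W\otimes\C^N,\qquad V=(U\otimes\Id)(R\otimes X).
\]
Write $B_V(z)$ as an $N\times N$ matrix of operators on $W$, and let $b(z)$ be the scalar matrix obtained by applying $\omega_W$ to each entry. This operation preserves the order of Hermitian matrices, and $\Tr b=N\beta_V$. Since $|W\otimes\C^N|_q=N|W|_q$, Lemma~\ref{lem:count}(b) gives
\begin{equation}\label{eq:below}
\int\Tr b\,d\gamma\ \ge\ \frac{|X|_q}{|W|_q}=\sum_\Sigma(|\Sigma|-k)_+\prod_{j\in\Sigma}p_j\prod_{j\notin\Sigma}(1-p_j).
\end{equation}
The right side tends to $\E(\nu'-k)_+$ as $\varepsilon\to0$.

We now bound $\Tr b(z)$ from above. Denote by $\Pi_Y$ the orthogonal projection onto a subspace $Y$ of $\C^N$. The elements of $V$ take their values in $W\otimes C$, so $0\le b(z)\le\Pi_C$. The $j$-th coordinate of an element of $V$ belongs to $I_j^{x_j}\otimes\bigotimes_{i\ne j}W^{(i)}$. By \eqref{eq:extremal} and Lemma~\ref{lem:count}(c), it follows that
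\[
b_{jj}(z)\le\beta_{I_j}(z-x_j).
\]
For each $\Sigma$, the coordinate projection $\Pi^\Sigma$ onto the indices outside $\Sigma$ vanishes on $C_\Sigma$ and is injective on the orthogonal complement of $C_\Sigma$ in $C$. Hence there is a constant $M$, depending only on $C$, such that $\Pi_C\le\Pi_{C_\Sigma}+M\,\Pi_C\Pi^\Sigma\Pi_C$ for every $\Sigma$. Take the trace against $b(z)$, with $\Sigma=\{j:z\notin x_j+A_j\}$. We get
\[
\Tr b(z)\le(\nu(z)-k)_++M\sum_j\one_{A_j}(z-x_j)\,\beta_{I_j}(z-x_j).
\]
By the Cauchy--Schwarz inequality and $\beta_{I_j}\le1$, the $\gamma$-integral of the $j$-th term of the sum is
\[
\int_{A_j}\beta_{I_j}(z)\,e^{-2\operatorname{Re}z\cdot\overline{x_j}-|x_j|^2}d\gamma(z)\le e^{|x_j|^2}\sqrt\varepsilon .
\]
Comparing with \eqref{eq:below} and letting $\varepsilon\to0$ proves \eqref{eq:goal}. This establishes Theorem~\ref{thm:count}, and Theorem~\ref{thm:main} follows as explained in the introduction. \qed

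\medskip

We close with the two negative statements announced in the introduction. First, \eqref{eq:sets} cannot be proved by adding one set at a time. In $\C^2$, take finitely many planks $\{|z_1-\zeta z_2|<\eta\}$ with $|\zeta|\ge1$. If $\eta$ is small and the values of $\zeta$ are dense enough, the complement $\Omega$ of their union is arbitrarily close in measure to the cone $\{|z_1|<|z_2|\}$. Conditionally on this cone, the event $\{|z_1|\ge1\}$ has probability $e^{-2}$, while its unconditional probability is $e^{-1}$. So $\Omega$ is negatively correlated with the complement of the plank $\{|z_1|<1\}$.

Second, the real analogue of \eqref{eq:sets} is false; see \cite{Kunisky} for the state of the real problem. Let $v_1,v_2,v_3$ be unit vectors of $\R^2$ spanning lines at angles $\pi/3$, and let $G$ be a standard real Gaussian vector. Since $\min_j|\langle G,v_j\rangle|\le|G|/2$, we have
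\[
\mathbb P\big(|\langle G,v_j\rangle|\ge s\text{ for all }j\big)\le e^{-2s^2},
\]
whereas the product of the three probabilities is $e^{-(3/2+o(1))s^2}$. This example concerns level sets only. It leaves open whether the real product inequality of \cite{OG} extends from powers of linear forms to powers of arbitrary norms, and our method does not answer that question.

\end{document}
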